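# Positive solutions of −Δu = f(u), f ≥ 0, in convex planar domains have exactly one critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive solution of the Dirichlet problem for $-\Delta u=f(u)$, $f\ge0$, in a bounded convex planar domain has exactly one critical point, a nondegenerate maximum. This removes the stability hypothesis from the theorem of Cabré and Chanillo. No growth, monotonicity or convexity of $f$ is assumed, and no symmetry or smoothness of the domain. The proof integrates the local Pohozaev identity to a family of mean-convex surfaces in $\mathbb R^3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded convex domain, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ solve
$$-\Delta u=f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$

Lions [16] conjectured that the superlevel sets of $u$ are convex when $f\ge0$. This is false (Hamel–Nadirashvili–Sire [12]), even for stable solutions (Zhang [22]). The more basic question, whether $u$ has only one critical point, has remained open; see [7] for a recent account. To my knowledge, the best positive results are the following.

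* **Stable solutions.** Cabré and Chanillo [4] proved that the critical point is unique and nondegenerate if $f\ge0$, $\partial\Omega$ has positive curvature, and $-\Delta-f'(u)\ge0$. De Regibus, Grossi and Mukherjee [6] allowed the curvature to vanish. The torsion function [18] and the first eigenfunction [3] are the classical cases.
* **Symmetric domains.** The method of moving planes [8] applies to domains with two orthogonal axes of symmetry.
* **Concentrating solutions.** Particular equations are understood in asymptotic regimes; see Gladiali–Grossi [9] and Grossi–Takahashi [11].
* **Pure powers.** For $f(u)=u^p$, $p>1$, Lin [15] treated ground states. Very recently Chen, Luo, Peng, Zhong and Zhou [5] and Bartolucci, Cosentino, Dutta and Thizy [1] proved that every positive solution is a ground state. Their results concern this homogeneous nonlinearity only, and they yield convex level sets, which is impossible for general $f$.

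We settle the question for all solutions and all nonnegative nonlinearities of class $C^{1,\alpha}$.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be any bounded convex domain. Let $u$ solve (1.1), where $f$ is nonnegative and of class $C^{1,\alpha}$ on $[0,\max u]$ for some $\alpha\in(0,1)$. Then $u$ has exactly one critical point, and $D^2u$ is negative definite there. In particular, $\{u>s\}$ is a topological disc for $0<s<\max u$.*

By [12, 22], "disc" cannot be improved to "convex set". Convexity of $\Omega$ cannot be dropped either: the torsion function of a nearly convex domain can have arbitrarily many maxima [10].

The theorem applies to solutions of any Morse index for $f=\lambda e^u$, $\lambda(1+u)^p$, $\lambda u+u^p$ and $\lambda ue^{u^2}$, with $\lambda>0$ and $p>1$. It also applies to $-\Delta\psi=e^{\lambda\psi}/\int_\Omega e^{\lambda\psi}$ for every $\lambda\in\mathbb R$. Thus, at every energy, each Onsager mean field equilibrium in a convex container is a single vortex with nested streamlines.

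### Method and credits

Bartolucci, Jevnikar, Lee and Yang [2] prove nondegeneracy of bubbling solutions without using stability. Their key tool is a local Pohozaev identity, in linearized form, evaluated on circles around the peaks.

We use the translational Pohozaev identity on all curves at once. Its flux defines a map $Y:\Omega\to\mathbb R^2$. The surfaces $(Y-cx,u)$ deform the graph of $u$ and, after a change of the height variable, are mean convex. They therefore continue to bound an immersed solid as $c$ increases. We show that a saddle of $u$ is incompatible with this.

For harmonic $u$ these surfaces are minimal (compare Traizet [21]), and the deformation is that of López and Ros [17], which Ros [20] applied to convex boundaries. That mean convexity preserves the property of bounding an immersed solid is a known principle; see [14]. The closed convex curve $Y(\partial\Omega)$ encodes the flux measure used in [1, 5].

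The main difficulty is that the surfaces may become singular before $c$ reaches the saddle. We repair them by solving a first order equation, (3.2) below, whose characteristics correspond to radial solutions. This step ends with an index count in the spirit of Hopf and Mira [19].

Besides standard elliptic theory, we use three classical facts on connected planar domains.

* **(T1)** (Hartman–Wintner [13].) Let $d\not\equiv0$ solve $\Delta d+\mathbf b\cdot\nabla d+kd=0$ with locally bounded coefficients. Near each point, $d$ is a nonzero homogeneous harmonic polynomial plus terms of higher order.
* **(T2)** (Similarity principle [23].) If $h\in C^1$ satisfies $|h_{\bar z}|\le C|h|$ locally, then $h$ is locally a holomorphic function times a continuous nonvanishing function.
* **(T3)** (Quasiregular maps [24].) A uniformly bounded sequence of $C^1$ maps with $|DG_n|^2\le C\det DG_n$ has a locally uniformly convergent subsequence. The limit is constant or has discrete fibres.

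## 2. The Pohozaev potential

Identify $\mathbb R^2$ with $\mathbb C$, and put
$$F(s)=\int_0^sf,\qquad \sigma=|\nabla u|,\qquad P=\tfrac12\sigma^2+F(u).$$
Where $\sigma>0$, write $\nu=-\nabla u/\sigma=e^{i\theta}$ and $\tau=i\nu$. The subscripts $\nu,\tau$ denote directional derivatives. Thus $\theta_\tau$ is the curvature of the level line.

We have $D^2u=-\nu\otimes\nabla\sigma-\sigma\,\tau\otimes\nabla\theta$. Symmetry gives $\sigma_\tau=\sigma\theta_\nu$, and the equation gives $\sigma_\nu=f(u)-\sigma\theta_\tau$. Hence
$$P_\nu=-\sigma^2\theta_\tau,\quad P_\tau=\sigma^2\theta_\nu,\qquad\text{so}\qquad \nabla P\cdot\nabla\theta=0,\quad \operatorname{div}(\sigma^{-2}\nabla P)=0. \tag{2.1}$$

The local Pohozaev identity for translations is
$$\operatorname{div}\Big(\nabla u\otimes\nabla u-\big(\tfrac12\sigma^2-F(u)\big)I\Big)=(\Delta u+f(u))\nabla u. \tag{2.2}$$
For a solution, the rows of the cofactor matrix of this tensor are therefore closed. So there is a map $Y:\Omega\to\mathbb R^2$ with
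$$DY=PI-\nabla u\otimes\nabla u. \tag{2.3}$$
For $c\in\mathbb R$ set $Y_c=Y-cx$ and $\varepsilon=P-c$. Then
$$\partial_\tau Y_c=\varepsilon\tau,\qquad \partial_\nu Y_c=(\varepsilon-\sigma^2)\nu. \tag{2.4}$$

Let $X$ be a $C^2$ immersion of an oriented surface in $\mathbb R^3$. We call the unit normal $N$ in the direction of $\partial_1X\times\partial_2X$ *outward*, and put $II=-N\cdot D^2X$. A **pinch** is a pair of points $p,p'$ such that
$$X(p)=X(p'),\qquad N(p)=-N(p'),\qquad II_p+II_{p'}\le0\ \text{ on the common tangent plane.}$$

The sum $II_p+II_{p'}$ is the Hessian of the difference of two local graphs. Pinches are therefore invariant under orientation-preserving diffeomorphisms of the ambient space. When immersions converge in $C^2$ to an immersion, a limit of pinches is a pinch.

For a surface of the form $X=(\Gamma,u)$, the component $N_3$ has the sign of $\det D\Gamma$.

**Lemma 2.** *Suppose that $-\Delta u=f(u)>0$, $F(u)>c$ and (2.3) hold on an open set. There $(Y_c,u)$ is an immersion without pinches, and the horizontal part of its normal is a positive multiple of $-\nabla u$.*

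*Proof.* Let $h'=\sqrt{2(F-c)}$ and $\beta=h'(u)$, so that $\varepsilon=(\beta^2+\sigma^2)/2>0$. It suffices to treat $X=(Y_c,h(u))$. By (2.3),
$$DX^{T}DX=\varepsilon^2I+(\sigma^2-2\varepsilon+\beta^2)\nabla u\otimes\nabla u=\varepsilon^2I,\qquad N=\varepsilon^{-1}(-\beta\nabla u,\ \varepsilon-\sigma^2).$$
Since $DY$ is symmetric, $\Delta Y=\nabla\operatorname{div}Y=2f(u)\nabla u$. Thus
$$\Delta X=f(u)\Big(2\nabla u,\ \frac{\sigma^2-\beta^2}{\beta}\Big),\qquad \operatorname{tr}II=-\frac{N\cdot\Delta X}{\varepsilon^2}=\frac{2f(u)}{\beta\varepsilon}>0.$$
A sum of two forms with positive trace is not negative semidefinite. ∎

Let $X:S\to\mathbb R^3$ be an immersed closed surface. A **filling** of $X$ is a compact 3-manifold $W$ with $\partial W=S$, together with an immersion $\Phi:W\to\mathbb R^3$ that extends $X$ and for which $N$ points out of $W$.

**Lemma 3.** *Let $X_t:S\to\mathbb R^3$, $t\in[0,1]$, be immersions of a closed surface, without pinches and continuous in $C^\infty$. If $X_0$ has a filling, so does $X_1$.*

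*Proof.* Fix $r_0>0$ such that all principal curvatures of all $X_t$ are less than $1/(2r_0)$ in modulus. Give a filling $W$ of $X_t$ the pulled-back flat metric. Let $\exp(p,l)$ be the point at distance $l$ along the inward normal geodesic from $p\in S$. Let $r(W)\in(0,r_0]$ be the largest $r\le r_0$ such that $\exp$ is defined and injective on $S\times[0,r)$.

We claim that $r(W)\ge r_1$ for some $r_1>0$ independent of $t$ and $W$.

Suppose $r=r(W)<r_0$. By compactness, $\exp$ extends to $S\times\{r\}$. The set $\exp(S\times[0,r))$ is open and contains $\partial W$. By injectivity it contains no point $\exp(p,r)$. So $\exp$ continues beyond $r$ as a local diffeomorphism, and maximality gives $p\ne p'$ with $\exp(p,r)=\exp(p',r)$.

The two pieces of open collar that meet at this point are disjoint. Hence $N(p)=-N(p')$, and the second fundamental forms of the parallel surface $X_t-rN$ at $p$ and $p'$ have a nonpositive sum. If $r(W_n)\to0$ along a sequence, these pairs subconverge to a pinch of some $X_t$. This proves the claim.

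If $|t'-t|$ is small, uniformly in $t$, then $X_{t'}$ is, after reparametrization, a normal graph over $X_t$ of height less than $r_1/2$. Attach an outer collar to $W$ and cut along this graph. The result is a filling of $X_{t'}$. Finitely many such steps reach $t=1$. ∎

## 3. The smooth case

The next proposition allows the equation to fail at high levels. This freedom is used in Section 5. For a true solution, hypothesis (H2) follows from Lemma 2.

**Proposition 4.** *Let $\Omega$ be smooth, bounded and convex, with boundary curvature $\kappa>0$. Let $f\in C^\infty(\mathbb R)$ be positive. Let $u\in C^\infty(\overline\Omega)$ satisfy $\Delta u<0$ in $\Omega$ and $u=0$ on $\partial\Omega$. Let $0<s_*<s_1<\max u$ and $Y\in C^\infty(\overline\Omega,\mathbb R^2)$. Assume:*

* **(H1)** *On $\{u<s_1\}$, the equation $-\Delta u=f(u)$ and (2.3) hold, and all critical points of $u$ are nondegenerate.*
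* **(H2)** *On $\{u\ge s_1\}$, the map $(Y_c,u)$ is an immersion without pinches for every $c\le F(s_*)$.*

*Then $u$ has no critical point in $\{u\le s_*\}$.*

Suppose, to the contrary, that the lowest critical value $s_0$ satisfies $s_0\le s_*$. By Hopf's lemma, $s_0>0$. Put $c_0=F(s_0)$.

For $0\le s<s_0$ the set $\{u\ge s\}$ is a closed disc. Hence $\{u\ge s_0\}$ and $\{0<u<s_0\}$ are connected.

Every critical point at level $s_0$ is a saddle. Indeed, minima are excluded by $\Delta u<0$, and a nondegenerate maximum would disconnect $\{u\ge s\}$ for $s$ slightly below $s_0$.

### 3.1. Coordinates below the saddle

Let $x_b(\theta)$ be the point of $\partial\Omega$ with outer normal $e^{i\theta}$, and let $P_b(\theta)=P(x_b(\theta))$. Put
$$D=\{x\in\overline\Omega:P<c_0\}\subset\{u<s_0\}.$$
This set may be empty.

**Lemma 5.** *The map $(\theta,P)$ is a diffeomorphism from $D$ onto $\{(\theta,r):P_b(\theta)\le r<c_0\}$.*

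*Proof.* By (2.1), $P_\nu=-\sigma^2\kappa<0$ on $\partial\Omega$. So $P$ has no local maximum on $\partial\Omega$. By (2.1) and (T1), it has no local extremum in $\{0<u<s_0\}$.

Let $a<c_0$. Every component of $\{P>a\}$ contains a local maximum of $P$, and so meets the connected set $\{u\ge s_0\}\subset\{P>a\}$. Thus $\{P>a\}$ is connected.

Suppose that $\nabla P(y)=0$ and $P(y)=a$. By (T1), at least four sectors on which $P-a$ alternates in sign meet at $y$. Joining two positive sectors gives a Jordan curve in $\{P>a\}\cup\{y\}$ that encloses points with $P<a$. Then $P$ has an interior local minimum in $D$, which is impossible.

So $\nabla P\ne0$ in $D$. The flow of $\nabla P/|\nabla P|^2$ preserves $\theta$, increases $P$ at unit speed, and points inward on $\partial\Omega$. Every backward orbit reaches $\partial\Omega$, and every forward orbit continues as long as $P<c_0$. Since $\theta$ parametrizes $\partial\Omega$, the lemma follows. ∎

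We write $x(\theta,r)$ for the inverse map.

### 3.2. The deformation

Call a smooth map $\Gamma:\overline\Omega\to\mathbb R^2$ **admissible** if $\Gamma|_{\partial\Omega}$ is an embedding and $(\Gamma,u)$ is an immersion of $\Omega$ without pinches. Consider the smooth closed surface and the map
$$S=\{(x,x_3):x\in\overline\Omega,\ x_3^2=u(x)\},\qquad X_\Gamma(x,x_3)=(\Gamma(x),x_3).$$

If $\Gamma$ is admissible, then $X_\Gamma$ is an immersion without pinches. For $x_3\neq0$ this follows from the change of variable $x_3\mapsto x_3^2$ and reflection symmetry. Along $x_3=0$ the tangent plane is spanned by $\tau$ and $\partial_3$, and there are no double points.

The surface $X_{\mathrm{id}}$ has the filling $\{x_3^2\le u\}$. For $t\in(0,1]$,
$$(1-t)x+tY=tY_c,\qquad c=1-1/t\le0. \tag{3.1}$$
These maps are admissible by Lemma 2, (H2) and (2.4). Indeed, the boundary curve has $\theta$-derivative $t(\varepsilon/\kappa)\tau$, so it is strictly convex. By Lemma 3, $X_Y$ has a filling.

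We now continue the path to positive $c$.

**Lemma 6.** *For each $\bar c\in(c_0/2,c_0)$ there is a smooth family of admissible maps $\Gamma_c$, $0\le c\le\bar c$, with $\Gamma_0=Y$ and the following properties.*

**(a)** *$\Gamma_c=Y_c$ on $\{F(u)\ge c\}$, and $\det D\Gamma_c<0$ on $\{F(u)\le c\}$.*

**(b)** *Let $K$ be a compact subset of*
$$\mathcal O=\{0<u<s_1,\ \ \tfrac12\sigma^2>|F(u)-c_0|\}.$$
*For $\bar c$ close to $c_0$, we have $|\Gamma_{\bar c}|\le C_K$ and $|D\Gamma_{\bar c}|^2\le-C_K\det D\Gamma_{\bar c}$ on $K$, with $C_K$ independent of $\bar c$.*

*Proof.* For $c\in[0,\bar c]$ put
$$s(c)=F^{-1}(c),\qquad w=s(c)-u,\qquad e(w)=c-F(s(c)-w).$$
Then $e(0)=0$, $e'>0$, and $\sigma=\sqrt{2(\varepsilon+e(w))}$. We use the last formula to regard $\sigma$ as a function of $(w,\varepsilon)$.

Let $c_1=\frac12\min_{\overline\Omega}P\in(0,c_0/2]$. On $\{w\le0\}$ we have $\varepsilon>0$, because $s(c)$ is not a critical value. By compactness there is $\varepsilon_*>0$ such that, for all small $\delta>0$ and all $c\in[0,\bar c]$,
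$$\varepsilon\ge\varepsilon_*\ \text{ on }\{w\le2\delta\},\qquad 2\delta<s(c_1).$$

**Step 1: a first order equation.** For $w\ge\delta$ and $\varepsilon\ge0$ we solve
$$\lambda_w+\frac{\sigma\varepsilon}{\lambda}\lambda_\varepsilon=\sigma-\frac\varepsilon\sigma,\qquad \lambda=\delta^2\sigma\ \text{ at }w=\delta. \tag{3.2}$$
Put $b=\varepsilon/\sigma^2\in[0,\frac12)$. With $'=d/dw$, the characteristics satisfy
$$\varepsilon'=\sigma\varepsilon/\lambda,\qquad \lambda'=\sigma(1-b).$$
Along them,
$$\Big(\log\frac\sigma\lambda\Big)'=\frac\sigma\lambda(2b-1)+\frac{e'}{\sigma^2}\le\frac{e'}{2e}.$$
So $\sigma/\lambda$ is bounded on bounded $w$-intervals, and the characteristics exist for all $w\ge\delta$.

Let $\varepsilon_0$ be the initial value of $\varepsilon$, and put $J=\partial\varepsilon/\partial\varepsilon_0$ and $J_1=\partial\lambda/\partial\varepsilon_0$. While $J>0$, put $q=\varepsilon J_1/(\lambda J)$. Differentiating the characteristic equations gives $J_1'=\varepsilon J/\sigma^3$ and
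$$J'=\frac\sigma\lambda(1+b-q)J,\qquad q'=\frac\sigma\lambda\,(q^2-q+b^2),\qquad q=b\ \text{ at }w=\delta. \tag{3.3}$$

Since $b<\frac12$, the bounds $0\le q<\frac12$ persist, and $q>0$ when $\varepsilon>0$. Hence $J\ge1$. So $\varepsilon_0\mapsto\varepsilon$ is a diffeomorphism of $[0,\infty)$ for every $w$.

Thus (3.2) has a positive solution, smooth in $(w,\varepsilon,c)$, with $q=\varepsilon\lambda_\varepsilon/\lambda$ and $\lambda_w=\sigma(1-b-q)$. Writing $\rho(w)=\lambda(w,0)$, we obtain
$$0<\rho\le\lambda\le(\delta^2+w)\sigma,\qquad \rho'=\sqrt{2e}. \tag{3.4}$$

We also need a lower bound for $q$ that does not depend on $\delta$ or $c$. Fix a point $(w,\varepsilon)$ with $w\le s(c)$ and $\varepsilon>0$, and let $b_*=\varepsilon/(2\varepsilon+4c_0)$. Follow its characteristic backward until the second coordinate equals $\varepsilon/2$ or the initial line is reached. On this piece $e\le c_0$, so $b\ge b_*$. Also $d(\varepsilon q)/d\varepsilon=q^2+b^2$ by (3.3), and $q=b$ on the initial line. In either case $q\ge b_*^2/2$ at the given point. Therefore
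$$b_*^2\le k\le\frac1{2b_*},\qquad\text{where }k:=\frac qb=\frac{\sigma^2\lambda_\varepsilon}{\lambda}. \tag{3.5}$$

**Step 2: the corrected map.** Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $0<\delta'<\delta$, define on $\{P\ge c\}$
$$\Lambda=\chi\Big(\frac w\delta\Big)\delta^2\sigma+\chi\Big(\frac{w-\delta}{\delta'}\Big)(\lambda-\delta^2\sigma)\ \ge0,\qquad G_c=Y_c+\Lambda\nu.$$
Then $G_c=Y_c$ for $w\le\delta/2$, and $\Lambda=\lambda$ for $w\ge\delta+\delta'$.

Consider first the strip $0\le w\le\delta+\delta'$. At $w=\delta$ the function $\lambda-\delta^2\sigma$ vanishes, and its $w$-derivative is $(2e-\delta^2e')/\sigma=O(\delta)$. If $\delta'$ is small enough, depending on $\delta$, then $\Lambda\nu=O(\delta)$ in $C^1$ on the strip, uniformly in $c$. By (2.4), in the frame $(\nu,\tau)$,
$$DG_c=\tfrac12\sigma^2\operatorname{diag}(-1,1)+O(\delta).$$
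Fix $\delta<1$ and $\delta'$ so that, on the strip, $\det DG_c<0$ and the ratio of the singular values is at most 2.

Now let $w\ge\delta+\delta'$ and $\varepsilon>0$. By (2.1) and (2.4),
$$\partial_\nu G_c=(\varepsilon-\sigma^2+\sigma\lambda_w-\sigma^2\lambda_\varepsilon\theta_\tau)\,\nu+\lambda\theta_\nu\,\tau,$$
$$\partial_\tau G_c=\sigma^2\lambda_\varepsilon\theta_\nu\,\nu+(\varepsilon+\lambda\theta_\tau)\,\tau.$$
Equation (3.2) says exactly that $\varepsilon-\sigma^2+\sigma\lambda_w=-k\varepsilon$. Hence
$$DG_c=\begin{pmatrix}-k&0\\0&1\end{pmatrix}\begin{pmatrix}\varepsilon+\lambda\theta_\tau&-\lambda\theta_\nu\\ \lambda\theta_\nu&\varepsilon+\lambda\theta_\tau\end{pmatrix}. \tag{3.6}$$
The second factor is conformal. So $\det DG_c<0$ unless $DG_c=0$. In complex notation,
$$\partial_zG_c=\mu\,\overline{\partial_{\bar z}G_c},\qquad \mu=\frac{k-1}{k+1}\nu^2,\qquad|\mu|<1. \tag{3.7}$$

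**Step 3: the boundary curve.** Choose a smooth function $h>0$ with $0<h'\le1$ and $h(r)=r$ for $r\ge1$. Then $h(r)\ge r$ for all $r$. Let
$$0<\eta<\min\{\varepsilon_*,\,c_1,\,(c_0-\bar c)/2\}.$$
Define $j_c=\mathrm{id}$ on $\{P\ge c+\eta\}$, and on $D$ define
$$j_c(x(\theta,r))=x\Big(\theta,\ c+\eta\,h\Big(\frac{r-c}{\eta}\Big)\Big).$$
By Lemma 5, $j_c$ is a smooth orientation-preserving embedding of $\overline\Omega$ into $\{P>c\}$. It preserves $\nu$ and is the identity on $\{w\le2\delta\}$. Set
$$\Gamma_c=G_c\circ j_c,\qquad y_c=j_c\circ x_b.$$

We show that $G_c\circ y_c$ is an embedding for all $c$, if $\eta$ is small. Since $\nu(y_c(\theta))=e^{i\theta}$,
$$\tau\cdot(G_c\circ y_c)'=\varepsilon\,\tau\cdot y_c'+\Lambda. \tag{3.8}$$

*Case $c\le c_1$.* Here $j_c=\mathrm{id}$, and (3.8) equals $\varepsilon/\kappa+\Lambda>0$. The curve $G_c\circ x_b$ is an outward normal graph over the strictly convex curve $Y_c\circ x_b$. So it is embedded.

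*Case $c_1\le c\le\bar c$.* Here $\Lambda=\lambda$ along $y_c$. As $\eta\to0$, the curves $y_c$ have uniformly bounded derivatives. They converge, uniformly in $(\theta,c)$, to the Lipschitz curves
$$x_c(\theta)=\begin{cases}x_b(\theta)&\text{if }P_b(\theta)\ge c,\\ x(\theta,c)&\text{if }P_b(\theta)\le c.\end{cases}$$

Consider the closed curve $K_c=(Y_c+\rho(w)\nu)\circ x_c$. On $\partial\Omega$, $w$ is constant. On $\{P=c\}$ we have $\rho'=\sigma$, so $dY_c+\nu\,d\rho=0$ by (2.4). Therefore, almost everywhere,
$$K_c'(\theta)=\Big(\rho+\frac{(P_b-c)_+}{\kappa}\Big)\,ie^{i\theta}.$$
So $K_c$ is strictly convex, with outer normal $e^{i\theta}$. Since $\lambda\ge\rho$, the curve $G_c\circ x_c=K_c+(\lambda-\rho)e^{i\theta}$ is injective.

In (3.8), the term $\varepsilon\,\tau\cdot y_c'$ is positive where $P_b\ge c+\eta$, and is $O(\eta)$ elsewhere. Thus (3.8) has a positive lower bound independent of $c$ and of small $\eta$, while $|(G_c\circ y_c)'|$ stays bounded. The curves $G_c\circ y_c$ are therefore immersed, and injective on $\theta$-intervals of a fixed length. They converge uniformly to the compact family of injective curves $G_c\circ x_c$. Hence they are all embedded when $\eta$ is small. Fix such an $\eta$.

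**Step 4: no branch points.** Let $c>0$ and $R=j_c(\{u\le s(c)\})$. This is a closed annulus bounded by $y_c$ and $\{u=s(c)\}$. Put $H=\partial_{\bar z}G_c$.

By Step 2, at each point of $R$ either $DG_c=0$ or $|\partial_zG_c|<|H|$. The first alternative does not occur in the strip, nor on $y_c$, where (3.8) is positive. Near a zero of $H$, differentiating (3.7) gives
$$H_z=\mu_{\bar z}\overline H+\mu\overline{H_z},$$
so $|H_z|\le C|H|$. By (T2), applied to $\overline H$, the zeros of $H$ are isolated and have negative index.

Orient both boundary curves of $R$ counterclockwise, with tangent $T$. Along each of them, the vector
$$DG_c\,T=(\partial_zG_c)T+H\overline T$$
has positive $\tau$-component. So it winds once, as $\tau$ does. The term $H\overline T$ dominates and $T$ winds once, so $H$ winds twice along each curve. The indices of the zeros of $H$ in $R$ therefore sum to zero, and there are no zeros.

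This proves (a); the case $c=0$ is immediate from (2.4).

Now $\Gamma_c$ is admissible. At levels $u\le s(c)$, the map $(\Gamma_c,u)$ is an immersion with $N_3<0$, so no two normals are opposite. At higher levels, Lemma 2 and (H2) apply. The boundary curve is embedded by Step 3.

**Step 5: proof of (b).** On $K$ we have $\varepsilon\ge\min_K(P-c_0)>0$ and $j_{\bar c}=\mathrm{id}$. The bound on $|\Gamma_{\bar c}|$ follows from (3.4). For the distortion there are three regions.

* Where $w\le0$, the eigenvalues of $D\Gamma_{\bar c}$ are $\varepsilon$ and $F(u)-\bar c-\sigma^2/2$. For $\bar c$ near $c_0$ they have opposite signs and are bounded away from $0$ and $\infty$.
* In the strip, the ratio of the singular values is at most 2.
* Beyond the strip, the bound follows from (3.5) and (3.6). ∎

### 3.3. Proof of Proposition 4

**A path around the saddle.** Let $x^0$ be a saddle at level $s_0$. Using $f(u)=-\Delta u$ and the Cayley–Hamilton theorem, at $x^0$ we have
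$$D^2P=(D^2u)^2+f(u)D^2u=-\det(D^2u)\,I>0.$$
So $P>c_0$ in a punctured neighbourhood of $x^0$.

Take a short arc that avoids $x^0$ and crosses one of the two sectors of $\{u<s_0\}$ at $x^0$, with endpoints on the two sides of that sector. It lies in $\mathcal O$. Let $V\Subset\mathcal O$ be a connected open neighbourhood of this arc.

The set $V$ meets both sectors of $\{u>s_0\}$ at $x^0$. These sectors belong to different components of $\{u>s_0\}$. Otherwise a Jordan curve in $\{u>s_0\}\cup\{x^0\}$ would enclose points with $u<s_0$, contradicting $\Delta u<0$.

Let $\bar c_n\uparrow c_0$, and let $\Gamma^n$ be the final map given by Lemma 6 for $\bar c=\bar c_n$. Apply (b) and (T3) to the complex conjugates of the $\Gamma^n$. Along a subsequence, $\Gamma^n\to\Gamma^\infty$ locally uniformly in $V$. The limit equals $Y_{c_0}$ on $V\cap\{u>s_0\}$. It is therefore nonconstant and has discrete fibres.

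Let $Z$ be the image under $Y_{c_0}$ of the critical points at level $s_0$. This set is finite, so $V\setminus(\Gamma^\infty)^{-1}(Z)$ is open and connected. Choose in it a path $\gamma$ whose endpoints lie in different components of $\{u>s_0\}$.

For $a>s_0$ put
$$\Pi=\{u\le a,\ \det D\Gamma^n\ge0\}.$$
By (a) and (2.4), the points of $\Pi$ satisfy $s(\bar c_n)<u\le a$ and $\sigma^2/2\le F(a)-\bar c_n$. So $\Gamma^n(\Pi)=Y_{\bar c_n}(\Pi)$ lies in any prescribed neighbourhood of $Z$, once $a$ is close to $s_0$ and $n$ is large.

We can therefore fix $\Gamma=\Gamma^n$ and a regular value $a\in(s_0,s_1)$, below the values of $u$ at the endpoints of $\gamma$, such that
$$\Gamma(\gamma)\cap\Gamma(\Pi)=\emptyset. \tag{3.9}$$
Replace $\gamma$ by a subpath in $\{u\le a\}$ that joins two different components of $\{u=a\}$.

**The contradiction.** By Lemmas 3 and 6, $X_\Gamma$ has a filling $\Phi:W\to\mathbb R^3$. The slice $W_a=\{\Phi_3=\sqrt a\}$ is a compact flat surface. Its boundary is $\{u=a\}\times\{\sqrt a\}$.

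Each component of $\{u=a\}$ is a Jordan curve with outer normal $\nu$, since $\Delta u<0$. By Lemma 2 and (2.4), the corresponding boundary curve of $W_a$ has outer conormal $\nu$ and tangent $\tau$. Its total curvature is therefore $2\pi$.

By Gauss–Bonnet, a component of $W_a$ with $m$ boundary curves has Euler characteristic $m$. This is at most $2-m$, so $m\le1$. Thus *different components of $\{u=a\}$ lie in different components of $W_a$.*

On the other hand, for $x\in\gamma$, start at $(x,\sqrt{u(x)})\in\partial W$ and follow the vertical vector field $\Phi^*\partial_3$. It points into $W$, because $\det D\Gamma(x)<0$.

The orbit cannot return to $\partial W$ at a height $\le\sqrt a$. At a first return point $(x',\sqrt{u(x')})$ we would have $N_3\ge0$. Then $x'\in\Pi$ and $\Gamma(x')=\Gamma(x)$, contrary to (3.9).

So the orbit reaches $W_a$, at a point depending continuously on $x$. The endpoints of $\gamma$ do not move. We obtain a path in $W_a$ joining two different components of $\{u=a\}$. This contradiction proves Proposition 4. ∎

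## 4. Global maxima are nondegenerate

From now on $\Omega,f,u$ are as in Theorem 1, and $M=\max u$. We have $f(M)>0$. Otherwise the strong maximum principle, applied to $M-u$, would give $u\equiv M$.

**Lemma 7.** *At every point where $u=M$, the Hessian $D^2u$ is negative definite.*

*Proof.* Let $U$ solve $-U''=f(U)$ with $U(0)=M$ and $U'(0)=0$. It is even and concave, and it decreases strictly from $M$ to $0$ on some interval $[0,l]$. Using the inverse of this branch, define on $\overline\Omega$
$$m(x)=U^{-1}(u(x))-x_1.$$

We claim that $m$ has no local extremum at any $y\in\Omega$. The function $d=u-U(x_1+m(y))$ solves a linear equation $\Delta d+kd=0$, with $k$ bounded, on the convex set $\Omega\cap\{|x_1+m(y)|<l\}$. It vanishes at $y$. It is not identically zero, because $u$ tends to $0$ along the line $x_1=y_1$. By (T1), it vanishes on no open set.

Suppose $y$ is a local extremum of $m$. If $u(y)<M$, then $d$ has one sign near $y$, contradicting the strong maximum principle. If $u(y)=M$, then $\nabla d(y)=0$ and $d$ has one sign near $y$ in $\{x_1>y_1\}$, contradicting Hopf's lemma. This proves the claim.

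Consequently, every component of $\{m>0\}$ or of $\{m<0\}$ meets $\partial\Omega$. There $m=l-x_1$, so by convexity each of the two sets has connected intersection with $\partial\Omega$. Both sets are therefore connected. This holds in every Cartesian coordinate system.

Suppose now that $u(0)=M$ and that $(0,1)$ lies in the kernel of $D^2u(0)$. Then $u-U(x_1)=o(|x|^2)$. By (T1), its leading term is a homogeneous harmonic polynomial $Q$ of degree at least 3. Moreover $Q\le0$ on $\{x_1=0\}$.

After a reflection, the half-plane $\{x_1>0\}$ contains two sectors where $Q>0$, with a sector between them where $Q<0$. For $0<x_1<l$, the functions $m$ and $u-U(x_1)$ have opposite signs. For $x_1<0$, we have $m>0$. So $m$ alternates in sign on four short rays from $0$. By the Jordan curve theorem, $\{m>0\}$ and $\{m<0\}$ cannot both be connected, a contradiction. ∎

## 5. Proof of Theorem 1

It suffices to show that $u$ has no critical point below level $M$. Indeed, the gradient flow then shows that no two components of the compact set $\{u\ge s\}$ merge as $s$ decreases in $(0,M)$. By Lemma 7, two distinct maxima would lie in different components for $s$ near $M$. For small $s$ they would lie in the same component. So the maximum point is unique, and it is nondegenerate.

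Suppose, then, that $\nabla u(x^0)=0$ and $u(x^0)<M$. We perturb $u$ into a counterexample to Proposition 4. The linearized operator may have a kernel, so we allow a small source near the maximum, subject to zero Pohozaev flux.

Extend $f|_{[0,M]}$ to a compactly supported $C^{1,\alpha}$ function on $\mathbb R$. Choose $u(x^0)<s_*<s_1<M$ with $f>0$ on $[s_*,M]$. Choose an open disc $B\Subset\{u>s_1\}$.

Call a pair $(v,g)$, with $g\in C_c^\infty(B)$, **balanced** if
$$-\Delta v=f(v)+g\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega,\qquad \int g\nabla v=0.$$
Let $\mathcal G$ be the Dirichlet Green operator of $\Omega$. For a finite-dimensional space $E\subset C_c^\infty(B)$, the balanced pairs with $g\in E$ are the zeros of the $C^1$ map
$$\mathcal F:C(\overline\Omega)\times E\to C(\overline\Omega)\times\mathbb R^2,\qquad \mathcal F(v,g)=\Big(v-\mathcal G(f(v)+g),\ \int v\nabla g\Big).$$

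Balanced pairs close to $(u,0)$ satisfy $v>0$ and $\Delta v\le0$. To see this, note that $\{v<0\}$ has small measure and that $\Delta v+Cv\le0$ on it. By the maximum principle for sets of small measure, it is empty. Also $f(v)+g>0$ on $B$.

**Lemma 8.** *Let $(v,g)$ be balanced, with $v>0$ and $\Delta v\le0$, and let $y\in\Omega\setminus\overline B$. If $E\ni g$ is large enough, then:*

**(i)** *$D\mathcal F(v,g)$ is onto. Hence the nearby zeros of $\mathcal F$ form a finite-dimensional $C^1$ manifold $\mathcal M$.*

**(ii)** *The map $\mathcal M\to\mathbb R^5$ given by $(v,\nabla v,v_{11}-v_{22},v_{12})(y)$ is a $C^1$ submersion at $(v,g)$.*

*Proof.* Let $L=\Delta+f'(v)$, and define
$$\mathcal T:H^1_0(\Omega)\times C_c^\infty(B)\to H^{-1}(\Omega)\times\mathbb R^2,\qquad \mathcal T(\phi,h)=\Big(L\phi+h,\ \int(\phi\nabla g+v\nabla h)\Big).$$
Since $L$ is Fredholm, the range of $\mathcal T$ is closed and has finite codimension.

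Let $B'\Subset\Omega\setminus\overline B$ be a small disc centred at $y$. Suppose that $\omega\in L^2(B')$ and $(\psi,\xi)\in H^1_0(\Omega)\times\mathbb R^2$ satisfy
$$\langle\mathcal T(\phi,h),(\psi,\xi)\rangle=\int_{B'}\omega\phi\qquad\text{for all }(\phi,h). \tag{5.1}$$
Then $\psi=\partial_\xi v$ in $B$, and $L\psi+\partial_\xi g=\omega$. Since $L\partial_\xi v=-\partial_\xi g$, unique continuation gives
$$L(\psi-\partial_\xi v)=\omega,\qquad \psi-\partial_\xi v=0\ \text{ outside }\overline{B'}. \tag{5.2}$$

(i) Take $\omega=0$. Then $\partial_\xi v=\psi$ throughout $\Omega$. By boundary regularity, $\psi$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$.

If $\xi\ne0$, slide a small disc inside $\Omega$ in the direction $\xi$ until it first touches $\partial\Omega$, at a point $y'$. By convexity, $\xi$ is transversal to the boundary of the disc at $y'$. Hopf's lemma gives $\liminf_{t\downarrow0}v(y'-t\xi)/t>0$. This contradicts $\partial_\xi v\to0$ at $y'$.

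So $\xi=0$ and $\psi=0$, and $\mathcal T$ is onto. By elliptic regularity and the Fredholm property, $D\mathcal F$ is onto for some finite-dimensional $E$.

(ii) Interior Schauder estimates show that the map is $C^1$. Suppose $\omega\in L^2(B')$ is orthogonal to every $\phi$ with $(\phi,h)\in\ker\mathcal T$. Since $\mathcal T$ is onto, (5.1) holds for some $(\psi,\xi)$. By (5.2), $\omega$ is then orthogonal to every solution $\phi_0$ of $L\phi_0=0$ defined near $\overline{B'}$.

Hence each such $\phi_0$ is a limit of functions $\phi$ from $\ker\mathcal T$. The convergence holds in $L^2(B')$, and therefore in $C^2$ near $y$.

If $B'$ is small, the five quantities in (ii) can be prescribed arbitrarily for $\phi_0$. This follows by rescaling and perturbing the harmonic polynomials of degree at most 2. So $\ker\mathcal T$ maps onto $\mathbb R^5$, and it suffices to add five functions to $E$. ∎

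We now make three perturbations, each arbitrarily small.

**1. Making $x^0$ nondegenerate.** At $x^0$, a balanced $v$ satisfies
$$4\det D^2v=f(v)^2-(v_{11}-v_{22})^2-4v_{12}^2.$$
Lemma 8, applied at $(u,0)$, gives a nearby balanced pair $(v,g)$ with $\nabla v(x^0)=0$ and $\det D^2v(x^0)\ne0$.

**2. Smoothing $\Omega$ and $f$.** Take smooth convex domains $\Omega_n\uparrow\Omega$ with positive boundary curvature. Take smooth functions $f_n>f$ converging to $f$ in $C^1$. The Green operators $\mathcal G_n$ of $\Omega_n$, extended by zero, converge to $\mathcal G$ in operator norm on $C(\overline\Omega)$. Indeed, the maximum principle gives
$$\|\mathcal G-\mathcal G_n\|\le\sup_{\overline\Omega\setminus\Omega_n}\mathcal G1.$$

The corresponding maps $\mathcal F_n$ thus converge to $\mathcal F$ in $C^1$ near $(v,g)$. By Lemma 8(i) and the implicit function theorem, there are balanced pairs $(v_n,g_n)$ for $(\Omega_n,f_n)$ converging to $(v,g)$. The convergence of $v_n$ is uniform, and also holds in $C^2_{\rm loc}$.

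Each $v_n$ is smooth on $\overline{\Omega_n}$. As before, $v_n>0$, and now $\Delta v_n<0$. The nondegenerate critical point persists.

**3. Making all low critical points nondegenerate.** Fix $n$. The critical points of $v_n$ in $\{v_n\le s_1\}$ form a compact subset of $\Omega_n\setminus\overline B$. Apply Lemma 8(ii) at finitely many of them. Then $(x,\tilde v)\mapsto\nabla\tilde v(x)$ is a submersion for $x$ near this set and $\tilde v\in\mathcal M$ near $v_n$.

Its zero set is a $C^1$ manifold of the same dimension as $\mathcal M$. Apply Sard's theorem to the projection of this manifold to $\mathcal M$. We obtain an arbitrarily small balanced perturbation whose critical points below level $s_1$ are all nondegenerate.

**Conclusion.** A diagonal choice gives balanced pairs $(v_n,g_n)$ for $(\Omega_n,f_n)$ such that:

* $v_n\to u$ uniformly and in $C^2_{\rm loc}(\Omega)$, and $\Delta v_n<0$;
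* all critical points of $v_n$ below level $s_1$ are nondegenerate;
* $v_n$ has a critical point below level $s_*$.

It remains to construct the potential. Let $F_n$ and $P_n$ be the analogues of $F$ and $P$, and let $Y$ be the potential of $u$.

By (2.2), the rows of $P_nI-\nabla v_n\otimes\nabla v_n$ are closed outside $B$. Their periods around $B$ vanish, because $\int g_n\nabla v_n=0$. So they have a potential on $\overline{\Omega_n}\setminus B$. Suitably normalized, it converges to $Y$ in $C^2_{\rm loc}(\Omega\setminus\overline B)$.

Glue this potential to smooth approximations of $Y$, using a fixed cutoff that equals 1 near $\overline B$ and is supported in $\{u>s_1\}$. We obtain maps $Y^n\in C^\infty(\overline{\Omega_n},\mathbb R^2)$ converging to $Y$ in $C^2_{\rm loc}(\Omega)$. Hypothesis (H1) holds for large $n$.

For (H2), fix $s'\in(s_*,s_1)$. On the compact set $\{u\ge s'\}$ consider the maps
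$$\big((1-t)x+t(Y-F(s_*)x),\ u\big),\qquad 0\le t\le1.$$
They are immersions without pinches. For $t=0$ the map is a graph, and for $t>0$ Lemma 2 applies.

This property is open in $C^2$, and the family is compact. So for large $n$ it persists when $(Y,F,u)$ is replaced by $(Y^n,F_n,v_n)$. Since $\{v_n\ge s_1\}\subset\{u\ge s'\}$, rescaling as in (3.1) gives (H2).

Finally, alter $f_n$ outside the range of $v_n$ so that it is positive on $\mathbb R$. Proposition 4 now says that $v_n$ has no critical point in $\{v_n\le s_*\}$. This contradiction proves Theorem 1. ∎

The proof uses both the dimension and the sign of $f$. It does not address higher dimensions or nonlinearities that change sign on the range of $u$.
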